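\documentclass[12pt]{amsart}
\usepackage{amssymb,amsfonts,amsmath}
\usepackage[margin=1.0in]{geometry}
\usepackage{hyperref}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{conj}[theo]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[theo]{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\P}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Alb}{Alb}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\trdeg}{trdeg}
\DeclareMathOperator{\adj}{adj}

\title{Zero-cycles on varieties with arbitrary reduction over a $p$-adic field}
\author{Claude}
\date{Autonomous unpublished manuscript}

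\begin{document}

\begin{abstract}
Let $X$ be a smooth projective variety of dimension $d$ over a finite extension $K$ of $\Q_p$. We prove that if $p>(d+2)!$, then $CH_0(X)/n$ is finite for every $n$ and the Albanese kernel of $X$ is the direct sum of a finite group and a divisible group, as conjectured by Colliot-Th\'el\`ene. Nothing is assumed about the reduction of $X$ or the ramification of $K$, and no regular model of $X$ is needed. For the remaining primes we reduce the conjecture to local uniformization over $\F_p$. The proof shows that any sequence of points of $X$ has a subsequence that lifts, after extensions of degree prime to $p$, to a single regular scheme. This scheme is built from a uniformization theorem in characteristic $p$, and tilting bounds the dimension in which that theorem is needed.
\end{abstract}

\maketitle

\section{Introduction}

Let $K$ be a finite extension of $\Q_p$, and let $X$ be a smooth, projective, geometrically integral $K$-variety of dimension $d$. Write $A_0(X)$ for the degree zero part of the Chow group $CH_0(X)$. The \emph{Albanese kernel} of $X$ is
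\[T(X)=\ker\big(A_0(X)\to\Alb_X(K)\big).\]
It vanishes for curves and can be very large in higher dimension. The following conjecture, due to Colliot-Th\'el\`ene \cite{CT95} and restated by Raskind and Spiess \cite{RS}, predicts that only its divisible part is large.

\begin{conj}\label{conj}
The group $T(X)$ is the direct sum of a finite group and a divisible group.
\end{conj}

The part of the conjecture away from $p$ is known. Saito and Sato \cite{SS} proved it when $X$ has a suitable regular model, and Gabber's alterations of degree prime to $\ell$ remove this hypothesis \cite{CT11}. Such alterations are not available for $\ell=p$.

At $p$, the results in the literature concern special varieties. Raskind and Spiess \cite{RS} treated products of curves whose Jacobians have a mixture of good ordinary and split multiplicative reduction. Gazaki and Leal \cite[Theorem 1.2]{GL} treated products of elliptic curves with good or split multiplicative reduction, at most one of them supersingular. Their method was developed further in \cite{GH}, \cite{Gaz} and \cite{GLo}, and evidence for two supersingular factors is given in \cite{DLP}. Hiranouchi \cite{Hir} has recently shown that for two supersingular factors the cycle map modulo $p$ can fail to be injective. So finiteness does not follow from an embedding into \'etale cohomology.

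Our main result proves the conjecture for every variety, outside a finite set of primes that depends only on the dimension.

\begin{theo}\label{main}
If $p>(d+2)!$, then $CH_0(X)/n$ is finite for every $n\geq1$, and $T(X)$ is the direct sum of a finite group and a divisible group.
\end{theo}

For example, the conjecture holds for all threefolds when $p\geq127$. For a product of $d$ curves the bound is independent of the genera, so wild reduction is allowed.

\subsection{The remaining primes}
We do not prove Conjecture \ref{conj} unconditionally when $p\le(d+2)!$. For those primes the method gives the following.

\begin{theo}\label{main2}
The conclusions of Theorem \ref{main} hold for arbitrary $p$ in each of these cases:
\begin{enumerate}
\item[(a)] $X$ has a regular projective model over $\cO_K$;
\item[(b)] $d\le2$;
\item[(c)] varieties over $\F_p$ admit local uniformization.
\end{enumerate}
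\end{theo}

Case (a) contains the theorem of Gazaki and Leal, with any number of supersingular factors. The hypothesis in (c) follows from resolution of singularities over $\F_p$. Proofs of resolution in positive characteristic have recently been announced; see \cite{Tian} and the formalization reported in \cite[Remark 2]{JS}. We have not checked them and do not use them. Granting either one, (c) gives Conjecture \ref{conj} in full.

\subsection{Outline of the method}

\subsubsection*{Points on a regular scheme}
In Section 2 we show that the integral points of a regular scheme mapping to a model of $X$ generate a finite subgroup of $CH_0(X)/p$. The scheme need not be proper and may have any dimension. We combine a moving argument in the spirit of Gabber, Liu and Lorenzini \cite{GLL} with Deligne's use of the Weil bounds on curves of controlled degree (see \cite{EK}). We also show that finiteness of $CH_0(X)/p$ implies the conjecture.

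\subsubsection*{Uniformization in characteristic $p$}
We next uniformize valuations of dimension $D$ in characteristic $p>(D+1)!$, up to extensions of degree prime to $p$. We use Albanese's projection method, which Abhyankar \cite{Abh} used for threefolds, followed by Jung's method; see \cite[Chapter 2]{Kol} for both. Resolution over perfect fields of large characteristic is sketched in \cite{JS}. We need a local statement over imperfect fields, and we prove it in full. Only this step restricts $p$.

\subsubsection*{Mixed characteristic}
Finally we solve the equations of $X$ on a regular scheme, one power of the uniformizer at a time, as in N\'eron--Popescu desingularization. Each step introduces new variables, and the number of steps is not bounded in terms of $d$. The key observation is that, if all lifts are chosen generically, tilting confines every step to dimension $d+1$ over a suitable field.

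\subsection*{Notation}
We write $\pi$ for a uniformizer of $K$ and $k$ for the residue field. An \emph{arc} of an $\cO_K$-scheme is a point with values in $\cO_L$, for some finite extension $L/K$. For $x\in X(L)$, the class $[x]\in CH_0(X)$ is the push-forward of $[\Spec L]$. Enlarging $L$ multiplies this class by the degree of the extension.

\section{Zero-cycles and regular schemes}

There is no restriction on $p$ in this section.

\begin{lem}\label{pic}
Let $\mathcal C$ be proper and flat over $\cO_K$. A line bundle on $\mathcal C$ that is trivial modulo $p^{n+2}$ is divisible by $p^n$ in $\Pic(\mathcal C)$.
\end{lem}

\begin{proof}
By Grothendieck's existence theorem we may pass to the formal completion. There the bundle comes from $H^1(1+p^{n+2}\cO)$, and the $p^n$th power map $1+p^2\cO\to1+p^{n+2}\cO$ is an isomorphism of sheaves.
\end{proof}

\subsection{Finiteness modulo $p$}

\begin{prop}\label{finite}
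Let $\mathcal X$ be a projective model of $X$. Let $\mathcal U$ be a regular $\cO_K$-scheme of finite type with a morphism to $\mathcal X$. Then the arcs of $\mathcal U$ generate a finite subgroup of $CH_0(X)/p$.
\end{prop}

\begin{proof}
We may assume that $\mathcal U$ is affine, integral and flat, of relative dimension $n$. Embed it as an open subscheme of a normal projective flat $\cO_K$-scheme $\mathcal S$ mapping to $\mathcal X$. Let $Y$ be the reduced special fiber of $\mathcal S$, and let $Y^\circ\subset Y$ be the dense open set where both $Y$ and $\mathcal S$ are regular. Put $\mathcal S'=\mathcal S\times\P^1$.

Call an arc of $\mathcal S$ \emph{transversal} if its closed point maps to $Y^\circ$ and a local equation $t$ of $Y$ pulls back to a uniformizer of $L$. Then $e(L/K)$ is at most the largest multiplicity $m$ of a component of the special fiber. If $\theta\in\cO_L$ lifts a generator of the residue field of $L$, then $\theta$ and $t$ generate $\cO_L$ over $\cO_K$. So a transversal arc $x$ gives a closed immersion $(x,\theta)$ into $\mathcal S'$.

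\smallskip
\emph{Step 1: modulo $p$, every arc of $\mathcal U$ is a combination of transversal arcs.}
As $\cO_L$ is monogenic, the arc lifts to a closed immersion into $\mathcal U\times\P^1$. Its image $Z$ is a local complete intersection of codimension $n+1$ in $\mathcal S'$. For large $N$, the sheaf $\mathcal I_Z(N)$ is globally generated and its sections embed $\mathcal S'\setminus Z$.

By Bertini's theorem, $n+1$ sections with general reduction generate $\mathcal I_Z(N)$ along $Z$, and their other zeros on $Y\times\P^1$ form a finite \'etale subscheme of $Y^\circ\times\P^1$. Such sections exist over an unramified extension of degree prime to $p$. Their zero scheme is the disjoint union of $Z$ and of transversal arcs, and its generic fiber has class $c_1(\cO(N))^{n+1}$. The same argument with $Z=\emptyset$ represents this class by transversal arcs alone. Pushing forward to $X$ proves the claim.

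\smallskip
\emph{Step 2: transversal arcs of bounded residue degree have finitely many classes modulo $p$.}
The immersions $(x,\theta)$ pass through finitely many closed points $y$ of $\mathcal S'$. The ideal $I\subset\cO_{\mathcal S',y}$ of such an immersion has $n+1$ generators which, together with $t$, form a regular system of parameters. The ideal $I+(p^3)$ has bounded colength, so there are finitely many possibilities for it.

Suppose $I+(p^3)=I'+(p^3)$. Then $I$ and $I'$ have such generators that are congruent modulo $p^3$. Change one generator at a time. At each change, the other $n$ generators define a regular germ of dimension two. Apply Lemma \ref{pic} to its closure in $\mathcal S'$. It follows that $I$ and $I'$ give the same class modulo $p$.

\smallskip
\emph{Step 3: modulo $p$, a transversal arc $x$ of sufficiently large residue degree $f$ is a combination of transversal arcs of smaller residue degree.}
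Cover $Y^\circ$ by finitely many regular affine open sets $\mathcal W\subset\mathcal S$, each the complement of a hypersurface section. Choose them so that $Y\cap\mathcal W$ has an equation $t$, and so that there are functions $u_1,\dots,u_n$ inducing an \'etale map $Y\cap\mathcal W\to\A^n_k$. Fix one $\mathcal W$ containing $x$, and let $s$ be the coordinate on $\A^1$. Embed $\mathcal S'$ in projective space so that $\mathcal W\times\A^1=\{h\ne0\}$ for a homogeneous coordinate $h$, and so that $s,t,u_i$ are among the affine coordinates. All implied constants below depend only on these choices.

Write $u_i(x)=g_i(\theta,t(x))$, with $g_i\in\cO_K[s,t]$ of degree at most $f+m$. The equations $u_i=g_i(s,t)$ cut out on $(Y\cap\mathcal W)\times\A^1$ a curve $C^\circ$ that is \'etale of bounded degree over the $s$-line. On $\mathcal W\times\A^1$ they therefore cut out a scheme that is regular, flat and of dimension two along $C^\circ$. Let $\mathcal C$ be the closure in $\mathcal S'$ of its components that meet $C^\circ$. Then $(x,\theta)$ is a Cartier divisor on $\mathcal C$, and $\deg\mathcal C=f^{O(1)}$ by B\'ezout's theorem.

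Let $\mathcal Z$ be the reduction of $\mathcal C$ modulo $p^3$. Choose $M=f^{O(1)}$ bounding the lengths of its generic local rings. Let $\mathcal J_j\subset\cO_{\mathcal Z}$ be the ideal generated by the section $h^M(ht)^j$ of $\cO(M+j)$. It equals $(t^j)$ along $C^\circ$ and vanishes at the generic points outside $C^\circ$. Put
\[P_j=H^1\big(\mathcal Z,(1+\mathcal J_j)\cap\cO_{\mathcal Z}^\times\big).\]
Then $P_M=0$, and every Cartier divisor supported on $C^\circ$ has a class in $P_0$.

Let $\bar C$ be the closure of $C^\circ$ and $\tilde C$ its normalization. Let $\mathfrak n$ be the divisor on $\tilde C$ given by the conductor plus $2M\dv(h)$. The arithmetic genus of a reduced projective curve is at most the square of its degree. Hence $\deg\mathfrak n$ and the genera of the components of $\tilde C$ are $f^{O(1)}$.

Sheaves supported at closed points have no $H^1$. Up to such sheaves, the $j$th graded piece of our filtration is a quotient of $\cO_{\bar C}(-M-j)$ for $1\le j<M$. For $j=0$ it is the sheaf of units on $\bar C$ congruent to $1$ modulo $h^M$. So the cokernel of $P_{j+1}\to P_j$ is a quotient of
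\[H^1(\tilde C,\cO(-\mathfrak n))\quad(1\le j<M),\qquad\text{the ray class group }\Pic(\tilde C,\mathfrak n)\quad(j=0).\]

Let $\Sigma$ be the set of closed points of $C^\circ$ of degree less than $f$. We claim that $\Sigma$ generates $\Pic(\tilde C,\mathfrak n)$ when $f$ is large. Work on one component of $\tilde C$. Its constant field $\F_q$ has bounded degree $c$ over $k$. Put $r=\lfloor f/2c\rfloor$. By the Weil bounds, its part in $C^\circ$ has $q^r+O(f^{O(1)}q^{r/2})$ points over $\F_{q^r}$. For a ray class character of finite order that does not factor through the degree, the sum over these points is $O(f^{O(1)}q^{r/2})$. So a character that is trivial on $\Sigma$ factors through the degree. It is then trivial, since there are points over both $\F_{q^r}$ and $\F_{q^{r+1}}$. This proves the claim.

The same count shows that $\Sigma$ has exponentially large degree on each component. So $H^1(\tilde C,\cO(\Sigma-\mathfrak n))=0$. Thus $H^1(\tilde C,\cO(-\mathfrak n))$ is generated by polar parts $b/z$ at points $y\in\Sigma$, where $b,z\in\cO_{\mathcal C,y}$ and $z$ restricts to a uniformizer of $C^\circ$. In the $j$th graded piece, such a polar part is the class of the local divisor $\dv(z+bt^j)-\dv(z)$.

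Hence $P_0$ is generated by local divisors of the form $\dv(z)$ at points of $\Sigma$. These are transversal arcs of residue degree less than $f$. Lemma \ref{pic} completes Step 3, and the three steps prove the proposition.
\end{proof}

\subsection{Passing to the limit}

\begin{prop}\label{characters}
Every homomorphism $\chi:A_0(X)\to\Z_p$ vanishes on $T(X)$.
\end{prop}

\begin{proof}
Let $z\in T(X)$, and choose a finite extension $L/K$ such that $z_L$ is supported on rational points. These points define a cycle in the Albanese kernel of the Weil restriction $R$ of $X_L$ to $\Q_p$. The homomorphism $A_0(R)\to A_0(R_L)\to A_0(X)$ sends this cycle to $[L:K]z$. So we may assume that $K=\Q_p$, that $X$ has a rational point $o$, and that $d\ge2$.

\smallskip
\emph{The function $\Psi(x)=\chi([x]-[o])$ is analytic near $o$.}
By N\'eron smoothening \cite[3.1]{BLR}, some projective model is smooth at the reduction of $o$. Choose \'etale coordinates $u_1,\dots,u_d$ there, vanishing at $o$. For $a\in\Z_p^d$, let $\psi(a)$ be the value of $\Psi$ at the point $u=p^2a$ of that residue class. Fixing $a_2,\dots,a_d$ gives a proper flat curve in the model, smooth at the reduction of $o$. On this curve, the $n$th finite difference of $\psi$ in the first variable is the value of $\chi$ on the Cartier divisor with local equation
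\[g=\prod_{j=0}^n(s-jp^2)^{(-1)^{n-j}\binom nj},\qquad s=u_1-p^2a_1 .\]
For $n\ge1$, expand $\log g$ in powers of $p^2/s$. The terms of degree less than $n$ vanish, so $g\equiv1$ modulo $p^n$. By Lemma \ref{pic}, the difference is divisible by $p^{n-2}$. The same holds in each variable, and Lemma \ref{pic} also shows that $\psi$ is continuous. So the Mahler coefficient of index $(n_1,\dots,n_d)$ has valuation at least $\max_i n_i-2$. A continuous function whose Mahler coefficients decay geometrically is locally analytic \cite{Ami}.

\smallskip
\emph{The form $d\Psi$ is algebraic.}
Let $C\to X$ be a map from a smooth projective curve with a rational point over $o$, and let $J$ be the Jacobian of $C$. A homomorphism $J(\Q_p)\to\Z_p$ is a linear function of the logarithm. So $d\Psi|_C$ is the expansion of a regular form on $C$, and this form determines $\chi$ on $A_0(C)$.

Now let $u_1,\dots,u_d$ be any regular parameters of $\cO_{X,o}$, and put $E_u=\sum u_i\partial/\partial u_i$. Set $s=u_1$ and $v_i=u_i/u_1$. Then $K(X)/K(v)$ is the function field of a curve with a rational place at $s=0$. Spread it out to a smooth projective family over a dense open set $B$ of $v$-space, with a basis $\omega_1,\dots,\omega_g$ of relative regular forms. For every $v\in B(\Q_p)$, the series $(E_u\Psi)\,ds/s$ is a linear combination of the expansions of the $\omega_i$. Linear dependence is the vanishing of minors, and $B(\Q_p)$ is Zariski dense. So the same holds over $K(v)$, and $E_u\Psi\in K(X)$.

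Replacing $u_i$ by $u_i/(1+u_i)$ changes $E_u$ by $u_i^2\partial/\partial u_i$. So all partial derivatives of $\Psi$ are rational functions, and $d\Psi$ is a rational form $\omega$. It is regular on general complete intersection curves through $o$, hence on $X$. Therefore it comes from $\Alb_X$.

The abelian logarithm attached to $\omega$ gives a homomorphism $A_0(X)\to\Alb_X(\Q_p)\to\Q_p$. It agrees with $\chi$ on every smooth curve through $o$. Every zero-cycle is supported on such a curve, so $\chi$ vanishes on $T(X)$.
\end{proof}

\begin{cor}\label{criterion}
If $CH_0(X)/p$ is finite, then the conclusions of Theorem \ref{main} hold for $X$.
\end{cor}

\begin{proof}
Write $T=T(X)$ and $A_0=A_0(X)$, so that $CH_0(X)\simeq\Z\oplus A_0$. By \cite{SS} and \cite{CT11}, the group $A_0$ is the direct sum of a finite group and a group divisible by every integer prime to $p$. So $CH_0(X)/n$ is finite for all $n$.

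The group $I=A_0/T\subset\Alb_X(K)$ has finite torsion, and there are exact sequences $I[n]\to T/n\to A_0/n$. Hence $T/n$ is finite, and its order is bounded for $n$ prime to $p$. These sequences also give an injection $\widehat T\to\widehat A_0$ of $p$-adic completions, which are finitely generated $\Z_p$-modules. By Proposition \ref{characters}, every linear form on $\widehat A_0$ vanishes on $\widehat T$. So $\widehat T$ is finite.

Thus the order of $T/n$ is bounded for all $n$. If $n$ maximizes it, then $nT$ is divisible and $T\simeq nT\oplus T/n$.
\end{proof}

\section{The main theorems}

\subsection{A projection of small degree}
Albanese's method projects a variety repeatedly from a point and follows its degree. We follow instead the degree of the ramification divisor together with that of a boundary divisor.

\begin{prop}\label{albanese}
Let $\kappa$ be an infinite field of characteristic $p$, and let $F/\kappa$ be finitely generated of transcendence degree $D\geq2$, with $p>(D+1)!$. Let $v$ be a valuation of $F$, trivial on $\kappa$, with residue field $\kappa$. Let $A$ be a finitely generated $\kappa$-subalgebra of the valuation ring with fraction field $F$, and let $0\ne a\in A$.

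Then $F$ has a normal projective model whose local ring at the center of $v$ contains $A$, and whose henselization $R$ there has the following properties.
\begin{enumerate}
\item[(i)] For suitable $x_1,\dots,x_D\in F$, the ring $R$ is finite of rank less than $p$ over the henselization $R_0$ of $\kappa[x_1,\dots,x_D]$ at the origin.
\item[(ii)] There is $h\in R_0$, of order less than $p$ at the origin, such that $R[1/h]$ is \'etale over $R_0[1/h]$ and $a$ is a unit in $R[1/h]$.
\end{enumerate}
\end{prop}

\begin{proof}
Every finite-dimensional $\kappa$-subspace of $F$ has a basis whose elements have distinct values. The $p$th powers of such a basis are again linearly independent, so $F/\kappa$ is separable.

Call a finite-dimensional subspace $W\subset F$ \emph{birational} if the ratios of its elements generate $F$. Let $Y$ be the normalization of the projective variety defined by $W$, with hyperplane class $H$ and canonical class $K_Y$. Let $\partial$ be the reduced support of $\dv_Y(a)$. Define
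\[\rho(W)=(K_Y+(D+1)H)\cdot H^{D-1},\qquad\beta(W)=\partial\cdot H^{D-1},\qquad\Phi=\rho+\beta .\]
The number $\rho(W)$ is the degree of the different of a general finite projection $Y\to\P^D$. So $\Phi(W)\geq0$.

\smallskip
\emph{One projection.}
Let $W'\subset W$ be the hyperplane of elements of non-minimal value, and suppose that $W'$ is birational too. Its base ideal $I$ on $Y$ defines a finite subscheme containing the center of $v$. Choose general $s_1,\dots,s_D\in W'$ and $s_0\in W$. They define a finite separable map $Y\to\P^D$, with different $\mathcal R$. The functions $x_i=s_i/s_0$ generate a reduction of $I$ at the base points.

Let $\tilde R$ be the product of the henselizations of $Y$ at the base points. It is finite over $R_0$. Let
\[\mu,\qquad\delta,\qquad\nu\]
be the Samuel multiplicities of $I$ on $Y$, on $\mathcal R$ and on $\partial$, counted with residue degrees. By the projection formula for multiplicities \cite[4.3]{Ful}, $\mu$ is the rank of $\tilde R$ over $R_0$. Likewise, $\delta$ and $\nu$ are the orders at the origin of the push-forwards of $\mathcal R$ and $\partial$ from $\Spec\tilde R$ to $\Spec R_0$. The first push-forward is the discriminant divisor. Let $\mathfrak d\in R_0$ be an equation for it.

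Let $Y'$ be the normalized blow-up of $I$, with exceptional Cartier divisor $E$, and put $H'=H-E$. The invariants of $W'$ can be computed on $(Y',H')$. Near $E$, the variety $Y'$ is the normalization of the pull-back of the blow-up of the origin in $\P^D$. Let $\mathfrak D$ be the part supported on $E$ of the different over that blow-up, and put $\epsilon=\mathfrak D\cdot H'^{D-1}$. Thus $\epsilon$ is the discriminant exponent of $\tilde R$ at the order valuation of $R_0$. We claim that
\begin{equation}\label{eps}
\epsilon\le\delta,\qquad\text{and}\qquad\epsilon<\mu\ \text{ if }\ \mu<p.
\end{equation}

The second assertion holds because the ramification is then tame. For the first, make a linear change of the $x_i$ so that $\mathfrak d$ does not vanish on the $x_2$-axis. Consider the regular local ring of dimension two
\[R_0'=R_0[x_3/x_1,\dots,x_D/x_1]_{(x_1,x_2)} .\]
It has the same order valuation as $R_0$. Its prime $(x_1)$ lies over the generic point of the $x_2$-axis, where the cover is \'etale by purity. At its other primes of height one, it is a localization of $R_0$. So the normalization of $R_0'$ in the cover has discriminant divisor $\mathfrak dR_0'$. This normalization is free, because the dimension is two. A basis of it is integral at the order valuation and has discriminant $\mathfrak d$, up to a unit. This gives $\epsilon\le\delta$.

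On $Y'$, the form $dx_1\wedge\dots\wedge dx_D$ has divisor
\[\mathcal R'-(D+1)\dv(s_0)+(D-1)E+\mathfrak D,\]
where $\mathcal R'$ is the strict transform of $\mathcal R$. We have
\[H'^D=H^D-\mu,\quad H\cdot H'^{D-1}=H^D,\quad E\cdot H'^{D-1}=\mu,\quad\mathcal R'\cdot H'^{D-1}=\rho(W)-\delta .\]
Hence $\rho(W')=\rho(W)-\delta-2\mu+\epsilon$. The support of $\dv_{Y'}(a)$ lies in the union of $E$ and the strict transform of $\partial$. So $\beta(W')\le\beta(W)-\nu+\mu$. Together with \eqref{eps}, this gives
\begin{equation}\label{drop}
\Phi(W)-\Phi(W')\ \geq\ \mu+\nu+(\delta-\epsilon)\ \geq\ 0 .
\end{equation}

Suppose the left side of \eqref{drop} is less than $p$. Then $\mu<p$, so $\epsilon<\mu$, and therefore $\delta+\nu<p$. Let $R$ be the factor of $\tilde R$ at the center of $v$, and let $h$ be an equation for the push-forward of $\mathcal R+\partial$. Then (i) holds, and (ii) holds by purity and normality.

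\smallskip
\emph{Averaging.}
Let $A_m$ be the space of polynomials of degree at most $m$ in a fixed set of generators of $A$, and put $N_m=\dim A_m$. If $e$ is the degree of the projective closure of $\Spec A$, then
\[N_m=\frac{e\,m^D}{D!}+O(m^{D-1}),\qquad\Phi(A_m)=(D+1)\,e\,m^D+O(m^{D-1}).\]
Since $p>(D+1)!$, we can fix $m$ with $\Phi(A_m)<p(N_{m-1}-1)$.

Put $W_0=A_m$ and $W_{j+1}=W_j'$. Call $j$ \emph{good} if the minimal value on $W_j$ is attained by some $s\in A_{m-1}$. There are $N_{m-1}$ good indices. For a good index we have $sA_1\subset W_j$. So $W_j$ is birational, and the local ring of its model at the center of $v$ contains $A$.

Let $J$ be the last good index. All $W_j$ with $j\le J$ are birational, so \eqref{drop} applies for $j<J$. These decreases of $\Phi$ are nonnegative and have sum at most $\Phi(A_m)$. Hence the decrease is less than $p$ at some good index.
\end{proof}

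\subsection{Uniformization in characteristic $p$}

\begin{defn}
A valuation ring is \emph{special} if it is henselian and every polynomial of degree prime to $p$ over its fraction field has a root.
\end{defn}

Over such a ring, monic polynomials of degree less than $p$ split, and $m$th roots exist for $p\nmid m$. The property passes to ultraproducts, to quotients by prime ideals, and to intersections with relatively algebraically closed subfields.

A \emph{chart} of a valuation ring $V$ is a henselian regular local ring with a local homomorphism to $V$. A \emph{monomial} in a chart is a unit times a product of powers of members of one regular system of parameters.

\begin{theo}\label{uniformization}
Let $V$ be a special valuation ring containing an infinite field $\kappa$ of characteristic $p$. Let $A\subset V$ be a finitely generated $\kappa$-algebra of dimension $D$, with $p>(D+1)!$. Assume that the residue field of the valued field $\Frac A$ is separable algebraic over $\kappa$. Then for every nonzero $a\in A$, the inclusion $A\to V$ factors through a chart in which $a$ is a monomial.
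\end{theo}

\begin{proof}
By Hensel's lemma we may enlarge $\kappa$ inside the henselization of $\Frac A$, and assume that the residue field is $\kappa$. If $D\le1$, the valuation ring of $\Frac A$ is a field or a discrete valuation ring, and its henselization is the required chart. Let $D\geq2$, and argue by induction.

Take $R_0\subset R$ and $h$ from Proposition \ref{albanese}. The ring $R$ maps to $V$. If $h$ is a unit, then $R$ is the required chart. Otherwise make a linear change of coordinates and apply Weierstrass preparation. We may then assume that $h$ is a distinguished polynomial of degree less than $p$ in $u=x_D$, over the henselization $R_1$ of $\kappa[x_1,\dots,x_{D-1}]$ at the origin. It splits over $V$ as $\prod(u-c_i)$.

Let $A_1\subset V$ be generated by the $c_i$ over an \'etale neighborhood of the origin in $\A^{D-1}_\kappa$ that contains the coefficients of $h$. Then $A_1$ has dimension $D-1$. The residue field of $\Frac A_1$ is reached from $\kappa$ by extensions of degree less than $p$, so it is separable. By induction, $A_1\to V$ factors through a chart $S_1$ in which the product of the nonzero differences $c_i-c_j$ is a monomial. Let $S_2$ be the henselization of $S_1[u]$ at the center of $V$. Then $R_0\to V$ factors through $S_2$.

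Number the roots so that $v(u-c_1)$ is maximal, and take $T=u-c_1$ as the new regular parameter. By blowing up intersections of coordinate divisors, we can make all the monomial ideals $(T,c_1-c_i)$ principal, while keeping the total transform a simple normal crossings divisor \cite{Gow}. Let $S_3$ be the resulting chart at the center of $V$.

Consider $u-c_i=T+(c_1-c_i)$. If $v(T)>v(c_1-c_i)$, it is a unit of $S_3$ times $c_1-c_i$. Otherwise $T$ divides it, and the quotient is a unit by the maximality of $v(T)$. So $h$ is a monomial in $S_3$, say in the parameters $z_1,\dots,z_r$.

Put $m=(p-1)!$. Then $S_4=S_3[z_1^{1/m},\dots,z_r^{1/m}]$ is a chart. The \'etale cover $R[1/h]$ of $R_0[1/h]$ has degree less than $p$. By Abhyankar's lemma and purity, the normalization of $S_4$ in $R\otimes_{R_0}S_4[1/h]$ is finite \'etale over $S_4$. It receives $R$ and maps to $V$, so one of its local factors is a chart. Finally, $a$ divides a power of $h$ in $R$, so $a$ is a monomial in this chart.
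\end{proof}

We will use only the following consequence.

\begin{defn}
Condition $(U_D)$ is the following statement. Let $V$ be a special valuation ring of characteristic $p$, and let $A\subset V$ be a finitely generated ring. Suppose that $V$ contains an infinite field $\kappa$ such that $\kappa(A)$ has transcendence degree at most $D$ over $\kappa$, and has residue field separable algebraic over $\kappa$. Then $A\to V$ factors through a smooth $\F_p$-algebra.
\end{defn}

\begin{cor}\label{UD}
Condition $(U_D)$ holds if $p>(D+1)!$, or if $D\le3$, or if varieties over $\F_p$ admit local uniformization.
\end{cor}

\begin{proof}
A regular ring containing $\F_p$ is a filtered colimit of smooth $\F_p$-algebras \cite{Pop}. So it suffices to factor $A\to V$ through a regular local ring. In the first case apply Theorem \ref{uniformization} to $\kappa[A]$. In the second use the resolution of reduced separated quasi-excellent schemes of dimension at most three \cite{CP}. The third case is immediate.
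\end{proof}

\subsection{From characteristic $p$ to mixed characteristic}
Let $\mathcal X\subset\P^n_{\cO_K}$ be the closure of $X$ in a projective embedding.

\begin{theo}\label{lifting}
Assume $(U_{d+1})$. Let $x_i\in X(L_i)$ be a sequence of points over finite extensions of $K$. Then there are a regular $\cO_K$-scheme $\mathcal U$ of finite type and a morphism $\mathcal U\to\mathcal X$ such that, for infinitely many $i$, the point $x_i$ lifts to an arc of $\mathcal U$ over an extension of $L_i$ of degree prime to $p$.
\end{theo}

We use the tilting equivalence \cite[Sections 3 and 5]{Sch} in the following form. Let $C$ be a completed algebraic closure of $K$, and choose $\varpi\in C^\flat$ with $\varpi^\sharp=\pi$. Let $\Omega\supset C$ be complete and algebraically closed, with an open bounded valuation subring $\Omega^+$. Then $\Omega^+/\pi=\Omega^{\flat+}/\varpi$. Moreover, tilting matches the complete algebraically closed subfields of $\Omega$ with those of $\Omega^\flat$ that contain $\varpi$.

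\begin{proof}
\emph{Step 1: two valuation rings with the same truncation.}
Embed $L_i$ in $C$. Let $t_i$ be a uniformizer of $L_i$, with a compatible system of roots in $C$. Let $k_i$ be the maximal extension of degree prime to $p$ of its residue field. Let $\Lambda_i$ be obtained from $L_i$ by making the unramified extension with residue field $k_i$ and adjoining $t_i^{1/m}$ for all $m$ prime to $p$. Every finite subextension of $\Lambda_i/L_i$ has degree prime to $p$.

Let $\Lambda_i'\subset C^\flat$ be the union of the Laurent series fields in the elements $(t_i^{1/m})^\flat$, with $p\nmid m$, over the finite subfields of $k_i$. The valuation rings of $\Lambda_i$ and $\Lambda_i'$ are special. They have the same image in $\cO_C/\pi=\cO_{C^\flat}/\varpi$, namely the $k_i$-algebra generated by the $t_i^{1/m}$.

Fix a nonprincipal ultrafilter on the indices. Let $V$ be the ultraproduct of the $\cO_{\Lambda_i}$. The $x_i$ define a point $x\in\mathcal X(V)$. By {\L}o\'s's theorem, it suffices to lift $x$ to a $V$-point of a regular scheme of finite type over $\mathcal X$.

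Let $\Omega^+$ be the ultrapower of $\cO_C$ modulo the intersection of the ideals $(\pi^j)$. It is a $\pi$-adically complete valuation ring with algebraically closed fraction field $\Omega$. The same construction with $\cO_{C^\flat}$ and $\varpi$ gives its tilt $\Omega^{\flat+}$. There is a map $V\to\Omega^+$. Let $V'\subset\Omega^{\flat+}$ be the image of the ultraproduct of the $\cO_{\Lambda_i'}$. Then $V'$ is special, and
\[V/\pi=V'/\varpi'\subset\Omega^+/\pi,\]
where $\varpi'\in V'$ generates the ideal $\varpi\Omega^{\flat+}$. The common residue field $k^*$ of $V$ and $V'$ is perfect and uncountable. It is a subfield of $V'$, and it has Teichm\"uller representatives $[c]=c^\sharp$ in $V$. Residue fields below are taken with respect to $\Omega^+$ and $\Omega^{\flat+}$.

\smallskip
\emph{Step 2: controlling the dimension.}
Choose a countably infinite perfect field $k_0$, with $k\subset k_0\subset k^*$, such that the subfield $K([k_0],x)$ of $\Omega$ has residue field $k_0$. Such a field is obtained by adjoining residues and their $p$-power roots countably many times. Choose $z_1,\dots,z_d\in\Omega^\flat$ such that the $z_j^\sharp$ lie in $K([k_0],x)$ and contain a transcendence basis over $K([k_0])$. By tilting, the residue field of $k_0(\varpi,z)$ is algebraic over $k_0$.

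Call a subfield $M\subset\Omega^\flat$ \emph{admissible} if it is the algebraic closure of
\[k_0(\varpi,z_1,\dots,z_d,\xi_1,\dots,\xi_s),\]
where the $\xi_j\in\Omega^{\flat+}$ have algebraically independent residues over $k_0$. Write $M^\sharp\subset\Omega$ for the untilt of the closure of $M$. We say that a $V$-point is \emph{defined over} $M^\sharp$ if its image in $\Omega$ is. The point $x$ is defined over every $M^\sharp$. We need two facts.

\smallskip
(A) \emph{If $M$ is admissible, every homomorphism from a finitely generated $\F_p$-algebra to $V'\cap M$ factors through a smooth $\F_p$-algebra.}

Let $F\subset M$ be the field generated over $k_0$ by the image, and let $\tilde F$ be its residue field. The field $F$ lies in a finite extension of $k_0(\varpi,z,\xi)$, and the valuation of the latter is the Gauss extension in the variables $\xi$. So $\tilde F$ lies in a finitely generated extension of $\bar k_0$. Since $k_0$ is perfect, $\tilde F/k_0$ has a separating transcendence basis. Lift it to a tuple $b$ in $F$, and put $\kappa=k_0(b)\subset V'\cap M$.

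The residual transcendence degree of $M/F$ is at most $\trdeg(M/F)$. Therefore
\[\trdeg(F/\kappa)=\trdeg(F/k_0)-\trdeg(\tilde F/k_0)\le\trdeg(M/k_0)-s\le d+1 .\]
Now apply $(U_{d+1})$ to the special valuation ring $V'\cap M$.

\smallskip
(B) \emph{Let $\mathcal P$ be \'etale over an affine space over $\cO_K$. Let $\bar y\in\mathcal P(V/\pi)$ have coordinates in the image of $M\cap\Omega^{\flat+}$, with $M$ admissible. After enlarging $M$, the point $\bar y$ has a lift to $\mathcal P_k(V'\cap M)$, and a lift to $\mathcal P(V)$ defined over $M^\sharp$.}

By Hensel's lemma it suffices to lift the coordinates of the affine space, since the remaining coordinates are algebraic over these. Lift them to a tuple $u$ in $V'$, and write $u=u_0+\varpi\xi'$ with $u_0$ in $M$ and $\xi'$ in $\Omega^{\flat+}$. We are free to add $\varpi'c$ to $u$, for any tuple $c$ in $k^*$. As $k^*$ is uncountable, we can make the residues of $\xi'$ algebraically independent over the residue field of $M$. Then adjoin $\xi'$ to $M$.

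For the second lift, recall that $M\cap\Omega^{\flat+}$ and $M^\sharp\cap\Omega^+$ have the same image in $\Omega^+/\pi$. So a lift $u$ in $V$ can be written in $\Omega$ as $u_0+\pi\eta$, with $u_0$ in $M^\sharp$ and $\eta$ in $\Omega^+$. Add $\pi[c]$ to make the residues of $\eta$ algebraically independent as before. Then adjoin to $M$ a tuple $\xi''$ with $\xi''^\sharp=\eta$.

\smallskip
\emph{Step 3: dividing equations by $\pi$.}
Fix a prime $\ell\ne p$. Suppose we are given a smooth affine $\cO_K$-scheme $\mathcal P$, functions $\tau,g_0,\dots,g_r$ on it, and a point $y\in\mathcal P(V)$ defined over some $M^\sharp$, such that
\[\tau(y)^\ell=\pi,\qquad g_j(y)=0\ \text{ for all }j .\]
We construct a smooth affine $\cO_K$-scheme $\mathcal P'$ over $\mathcal P$, a lift $y'\in\mathcal P'(V)$ of $y$ defined over some larger $M^\sharp$, and functions $g_j'$ on $\mathcal P'$, such that
\begin{equation}\label{divide}
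g_j\equiv\pi g_j'\pmod{\pi-\tau^\ell},\qquad g_j'(y')=0 .
\end{equation}

Shrink $\mathcal P$ so that it is \'etale over an affine space. By (B), the reduction of $y$ lifts to $y^\flat\in\mathcal P_k(V'\cap M)$. The element $\tau(y^\flat)^\ell$ generates $\varpi'V'$, and this ideal contains every $g_j(y^\flat)$. So $y^\flat$ extends to a homomorphism
\[\cO(\mathcal P_k)[w_0,\dots,w_r]/(g_j-\tau^\ell w_j)_j\longrightarrow V'\cap M .\]
By (A), it factors through a smooth $k$-algebra $B$. After localizing, $\Spec B$ is the special fiber of an affine scheme $\mathcal B$ that is \'etale over an affine space over $\cO_K$. By (B), the homomorphism $B\to V'/\varpi'=V/\pi$ lifts to a point $b\in\mathcal B(V)$ defined over a larger $M^\sharp$.

Let $\mathcal P'$ be the dilatation of $\mathcal B\times\mathcal P$ along the graph of $\Spec B\to\mathcal P_k$. The center is smooth over $k$, so $\mathcal P'$ is smooth over $\cO_K$ \cite[3.2]{BLR}. The point $(b,y)$ reduces into the graph modulo $\pi$, and $V$ is flat over $\cO_K$. So it lifts to $y'\in\mathcal P'(V)$, which is again defined over $M^\sharp$.

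Lift $w_j\in B$ to a function $\tilde w_j$ on $\mathcal B$. On $\mathcal P'$ we have $g_j-\tau^\ell\tilde w_j=\pi r_j$ for some function $r_j$. Put $g_j'=\tilde w_j+r_j$. This gives the congruence in \eqref{divide}. Evaluating it at $y'$ gives $\pi g_j'(y')=0$, hence $g_j'(y')=0$.

\smallskip
\emph{Step 4: Newton's lemma.}
The point $x$ lies in a standard affine chart $\Spec\cO_K[t_1,\dots,t_n]/I$ of $\mathcal X$. Put $r=n-d$. The ring $V[1/\pi]$ is local and $X$ is smooth. So there are $g_1,\dots,g_r\in I$, an $r\times r$ submatrix $J$ of their Jacobian matrix, and a polynomial $\beta$ with $\beta I\subset(g_1,\dots,g_r)$, such that $\beta(x)$ and $\det J(x)$ are units in $V[1/\pi]$. In particular $\det J(x)$ divides some power $\pi^c$ in $V$.

Let $\mathcal P$ be the affine space with coordinates $(t,\lambda,\tau)$, and put $g_0=\lambda\det J-\pi^c$. Apply Step 3 a total of $N=2c+2$ times, starting from the $V$-point
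\[\big(x,\ \pi^c/\det J(x),\ \pi^{1/\ell}\big).\]
We obtain a smooth $\cO_K$-scheme with a $V$-point. Let $\mathcal T$ be its closed subscheme $\pi=\tau^\ell$. On $\mathcal T$, all of $g_0,\dots,g_r$ are divisible by $\pi^N$. Let $\mathfrak m$ be the maximal ideal of the smooth scheme at the center of $V$. Then $\pi\notin\mathfrak m^2$ and $\tau\in\mathfrak m$. Hence $\mathcal T$ is regular at the center of $V$.

Introduce $r$ new variables $y$, to be added to the coordinates that correspond to the columns of $J$. Write $g=(g_1,\dots,g_r)$ and $J^*=\lambda\adj J$. On $\mathcal T$ we have $J^*J\equiv\pi^c$ modulo $\pi^N$. So Taylor's formula gives
\[J^*\,g(t+\pi^{c+1}y)=\pi^{2c+1}\big(y+\pi\Theta(y)\big)\]
for a vector $\Theta$ of polynomials over $\cO(\mathcal T)$. The subscheme $y+\pi\Theta(y)=0$ of $\mathcal T\times\A^r$ is \'etale over $\mathcal T$ along its special fiber. Our $V$-point lifts to it with $y=0$, because $g(x)=0$.

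Let $\mathcal U$ be a regular integral affine neighborhood of the center of $V$ in this subscheme. The functions $\det J^*$ and $\beta(t+\pi^{c+1}y)$ are nonzero on $\mathcal U$, because they are nonzero at the $V$-point. So $g$, and then all of $I$, vanishes at $t+\pi^{c+1}y$. This defines a morphism $\mathcal U\to\mathcal X$ through which $x$ factors.
\end{proof}

\subsection{Proof of Theorems \ref{main} and \ref{main2}}
By Corollary \ref{criterion}, it suffices to prove that $CH_0(X)/p$ is finite. If $X$ has a regular projective model, apply Proposition \ref{finite} to that model.

In all the other cases $(U_{d+1})$ holds, by Corollary \ref{UD}. Suppose that $CH_0(X)/p$ is infinite. Choose closed points $x_1,x_2,\dots$ whose classes modulo $p$ are distinct, and let $\mathcal U$ be given by Theorem \ref{lifting}. For infinitely many $i$, a multiple of $[x_i]$ by an integer prime to $p$ is the class of an arc of $\mathcal U$. By Proposition \ref{finite}, these $[x_i]$ lie in a finite subgroup of $CH_0(X)/p$. This is a contradiction. \qed

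\section{Applications}

\subsection*{Products of curves}

\begin{cor}
Let $C_1,\dots,C_d$ be smooth projective geometrically connected curves over $K$, with Jacobians $J_1,\dots,J_d$. Assume that $p>(d+2)!$, or that every $C_i$ has semistable reduction. Then $T(C_1\times\dots\times C_d)$ is the direct sum of a finite group and a divisible group. If $d\ge2$ and every $C_i$ has a rational point, the same holds for the Somekawa $K$-group $K(K;J_1,\dots,J_d)$.
\end{cor}

\begin{proof}
The first case is Theorem \ref{main}. In the second case, the product of projective semistable models is log regular. A log blow-up of it is then a regular projective model \cite{Niz}, and Theorem \ref{main2}(a) applies. The Somekawa group is a direct summand of the Albanese kernel by \cite[Corollary 2.4.1]{RS}.
\end{proof}

\subsection*{Rationally connected varieties}
Colliot-Th\'el\`ene has also conjectured that $A_0(X)$ is finite when $X$ is geometrically rationally connected.

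\begin{cor}
If $X$ is geometrically rationally connected and $p>(d+2)!$, then $A_0(X)$ is finite.
\end{cor}

\begin{proof}
Here $\Alb_X=0$, so $A_0(X)=T(X)$. By decomposition of the diagonal, this group is killed by a positive integer. Its divisible summand in Theorem \ref{main} is therefore zero.
\end{proof}

\end{document}
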